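\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathcal N}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\Hm}{\mathcal H}
\newcommand{\abs}[1]{\left\vert{#1}\right\vert}
\newcommand{\lj}{\lvert\log\e_j\rvert}
\newcommand{\leps}{\lvert\log\e\rvert}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
We study minimizers of
\[E_\e(u)=\int_\Omega W(x,u,\nabla u)+\frac1{\e^2}\int_\Omega f(u)\]
in dimension $n\ge3$, when their energy diverges as $\e\to0$. The density $W$ is comparable to $|\nabla u|^2$, and $f$ vanishes on a compact manifold with finite fundamental group. We prove that the energy concentrates, at order $\leps$, on a closed, Ahlfors regular, $(n-2)$-rectifiable set, and stays bounded away from that set. For frame-indifferent energies the limit is a stationary varifold whose density is determined by the topological charge. In particular, in the 3D Landau-de Gennes model with arbitrary coercive elastic constants, disclinations converge to disjoint straight segments that carry a common line tension and form a minimal connection. Results of this kind were known for $W=|\nabla u|^2$, where a monotonicity formula is available. We replace that formula by an energy improvement at scales larger than $\e$, following an idea introduced by Contreras and Lamy for bounded energies. The minimality of the limit is obtained by transplanting pieces of the minimizer from one point to another.
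\end{abstract}

\title{Line defects of manifold-valued maps with anisotropic energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ ($n\ge3$) be open. For $u\colon\Omega\to\R^k$ and $\e>0$ we consider
\[
E_\e(u;\Omega)=\int_\Omega W(x,u,\nabla u)+\frac1{\e^2}f(u).
\]
The potential $f\ge0$ vanishes exactly on a compact manifold $\N$, and the elastic density $W$ is comparable to $|\nabla u|^2$. A \emph{minimizer} in $\Omega$ is a map $u\in H^1_{loc}$ of locally finite energy such that $E_\e(u;U)\le E_\e(w;U)$ whenever $U\Subset\Omega$ is open and $w-u\in H^1_0(U)$.

If $W$ is a positive definite quadratic form in $\nabla u$, minimizers with bounded energy converge to $\N$-valued $W$-harmonic maps, and Contreras and Lamy \cite{CL} gave conditions under which the convergence is uniform away from the singularities of the limit. When $\N$ is not simply connected, however, the boundary conditions may force defects of codimension two, whose energy is of order $\leps$. These defects are the subject of this article.

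The main example is the Landau-de Gennes model of nematic liquid crystals. There $n=3$, the unknown $Q$ takes values in the traceless symmetric $3\times3$ matrices, and
\begin{align}
W_{LdG}(\nabla Q)&=L_1|\nabla Q|^2+L_2\,\partial_jQ_{ik}\partial_kQ_{ij}+L_3\,\partial_jQ_{ij}\partial_kQ_{ik},\label{WLdG}\\
f_{LdG}(Q)&=f_0-\frac a2|Q|^2-\frac b3\tr(Q^3)+\frac c4|Q|^4,\label{fLdG}
\end{align}
with $a,b,c>0$ and $f_0$ chosen so that $\min f_{LdG}=0$. The form $W_{LdG}$ is positive definite when
\begin{equation}\label{coercive}
L_1+L_2>0,\qquad 2L_1-L_2>0,\qquad 6L_1+L_2+10L_3>0.
\end{equation}
The manifold $\N$ is a real projective plane, and the defects in question are the disclination lines.

In the isotropic case $W=|\nabla u|^2$ the picture is well understood. For $\N=\mathbb S^1$ it goes back to \cite{LR,BBO}. For the Landau-de Gennes potential, Canevari \cite{Can} proved that the energy concentrates on a locally finite union of segments, away from which minimizers converge strongly. Canevari and Orlandi \cite{CO} identified the $\Gamma$-limit, and Fu, Wang and Wang \cite{FWW} obtained uniform $W^{1,q}$ bounds for $q<2$. Recently Canevari, Fu and Wang \cite{CFW1,CFW2} extended the analysis to more general vacuum manifolds, to higher dimensions and up to the boundary. Defects with unequal elastic constants have been studied in the plane \cite{BPP,KRSZ}. To our knowledge, the description of minimizers with line defects has remained open for unequal elastic constants in dimension three and higher.

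The isotropic theory relies on three tools:
\begin{itemize}
\item the monotonicity of $r^{2-n}E_\e(u;B_r)$, which carries energy bounds down to small scales;
\item the algebraic structure of the stress-energy tensor, which yields a rectifiable stationary limit through the theorem of Ambrosio and Soner \cite{AS};
\item sharp lower bounds on two-dimensional slices, which identify the density of the limit.
\end{itemize}
None of them is known to survive for a general $W$. We use comparison maps instead.

\subsection*{Concentration for general anisotropic energies.}

We take $W$ and $f\colon\R^k\to[0,\infty]$ to be Borel functions, and make two standing assumptions.
\begin{itemize}
\item There are constants $0<\lambda\le1\le\Lambda$ such that
\begin{equation}\tag{A1}\label{A1}
\lambda|\xi|^2\le W(x,z,\xi)\le\Lambda|\xi|^2\qquad\text{whenever }f(z)<\infty.
\end{equation}
\item The set $\N=\{f=0\}$ is a smooth, compact, connected submanifold without boundary, $\pi_1(\N)$ is finite, and
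\begin{equation}\tag{A2}\label{A2}
\begin{gathered}
\dist^2(\cdot,\N)\lesssim f\ \text{ on }\R^k,\qquad f\lesssim\dist^2(\cdot,\N)\ \text{ near }\N,\\
f(tz+(1-t)z')\lesssim1+f(z)\qquad\forall z\in\R^k,\ z'\in\N,\ t\in[0,1].
\end{gathered}
\end{equation}
\end{itemize}
Unless stated otherwise, the constants hidden in $\lesssim$ depend only on $n$, $\lambda$, $\Lambda$ and $f$. For the finer results we also assume \emph{frame indifference}: $W$ does not depend on $x$, and there is a continuous representation $\rho\colon SO(n)\to O(k)$ such that
\begin{equation}\tag{A3}\label{A3}
f(\rho(R)z)=f(z),\qquad W(\rho(R)z,\rho(R)\xi R^T)=W(z,\xi)\qquad\forall R\in SO(n).
\end{equation}
Thus the energy is unchanged when the sample and the order parameter are rotated together. It need not be invariant under rotations of the sample alone.

We consider minimizers $u_j$ of $E_{\e_j}$ in $\Omega$, with $\e_j\to0$, and suppose that for some $p\ge1$
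\begin{equation}\label{poly}
\sup_j\e_j^p\,E_{\e_j}(u_j;K)<\infty\qquad\text{for every compact }K\subset\Omega.
\end{equation}
This is weaker than the usual logarithmic bound, and no $L^\infty$ bound is required. We set
\[
\mu_j=\frac1{\lj}\Big(W(x,u_j,\nabla u_j)+\frac1{\e_j^2}f(u_j)\Big)\,dx .
\]
The \emph{charge} at a point of the defect set is the free homotopy class in $\N$, up to orientation, of the limit map along small circles around the defect (see \S\,\ref{ss:charge}). The following statement summarizes Theorems~\ref{t:set} and~\ref{t:frame}.

\begin{thm}\label{t:summary}
Assume \eqref{A1}, \eqref{A2} and \eqref{poly}. Along a subsequence, $\mu_j$ converges weakly$^*$ to a measure $\mu=\theta\,\Hm^{n-2}\res S$ with the following properties.
\begin{itemize}
\item \emph{Structure:} $S$ is closed in $\Omega$ and $(n-2)$-rectifiable. The measure $\mu(B_r(x))$ is comparable to $r^{n-2}$ whenever $x\in S$ and $B_{3r}(x)\subset\Omega$. The charge is nontrivial at $\Hm^{n-2}$-a.e.\ point of $S$.
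\item \emph{Compactness:} the energy of $u_j$ is locally bounded in $\Omega\setminus S$. The maps $u_j$ converge to an $\N$-valued map, weakly in $H^1_{loc}(\Omega\setminus S)$ and in $W^{1,q}_{loc}(\Omega)$ for all $1<q<2$.
\item \emph{Minimality:} under \eqref{A3}, the density $\theta$ depends only on the charge, and the varifold $(S,\theta)$ minimizes mass among its compactly supported deformations by diffeomorphisms. In particular it is stationary.
\item \emph{Dimension three:} under \eqref{A3}, if $n=3$ then $S$ is locally a finite union of segments. If moreover $\pi_1(\N)=\Z/2\Z$, then $\theta$ is constant and $S$ has no junctions.
\end{itemize}
\end{thm}

The starting point of the proof is the idea of \cite{CL}. There, monotonicity is replaced by an improvement of the energy from one scale to a fixed smaller one. This is proved by modifying the boundary values in a thin shell, and iterated as long as the scale is much larger than $\e$. We run this scheme at the logarithmic level, with a boundary modification lemma that keeps track of topology. The lemma gives the density bounds for $\mu$. It also forces $S$ to have large projections, and hence to be rectifiable. Finally, it allows us to cut a small ball out of $u_j$, rotate it, and paste it elsewhere. Under \eqref{A3} this shows that the line tension is isotropic, without our having to compute it.

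\begin{rem}
We comment on the scope of Theorem~\ref{t:summary}.
\begin{itemize}
\item The group $\pi_1(\N)$ may be nonabelian, as it is for biaxial nematics. Its finiteness is essential to the proof, so $\N=\mathbb S^1$ is not covered.
\item Since $f$ may take the value $+\infty$, the singular potential of \cite{BM} is allowed, provided its minimum is nondegenerate. One may then add elastic terms that are cubic in $Q$, as long as \eqref{A1} holds on the physical range of $Q$.
\item The results are interior ones. We do not compute the values of $\theta$, and we do not prove that they are independent of the sequence $(\e_j)$.
\end{itemize}
\end{rem}

\subsection*{Landau-de Gennes with unequal elastic constants.}

The energy \eqref{WLdG}--\eqref{fLdG} satisfies \eqref{A3} with $\rho(R)Q=RQR^T$. Combining Theorem~\ref{t:summary} with the results of \cite{CL} away from the lines, we obtain the following.

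\begin{thm}\label{t:LdG}
Let $\Omega\subset\R^3$ be bounded and open, and assume \eqref{coercive}. Let $Q_j$ be minimizers of the Landau-de Gennes energy in $\Omega$ satisfying \eqref{poly}. Along a subsequence, there are a closed subset $S$ of $\Omega$, a constant $\kappa>0$ and a map $Q_\star\colon\Omega\setminus S\to\N$ such that:
\begin{itemize}
\item[a)] $S$ is a locally finite union of disjoint straight segments, none of which ends inside $\Omega$, and $\mu_j\rightharpoonup\kappa\,\Hm^1\res S$.
\item[b)] If the boundary of a ball $B\Subset\Omega$ is transverse to $S$, the chords forming $S\cap B$ have the least total length among all pairings of their endpoints.
\item[c)] $Q_\star$ is a locally minimizing $W_{LdG}$-harmonic map in $\Omega\setminus S$, and it is non-orientable around each segment. The maps $Q_j$ converge to $Q_\star$ strongly in $H^1_{loc}(\Omega\setminus S)$, and locally uniformly outside $S$ and the singular set of $Q_\star$.
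\end{itemize}
\end{thm}

Section~\ref{s:int} contains the energy improvement and the estimates that follow from it. In Section~\ref{s:set} we describe the defect set for a general $W$, and in Section~\ref{s:frame} we treat frame-indifferent energies. The boundary modification lemma and a logarithmic lower bound are proved in two appendices.

\section{Interior estimates}\label{s:int}

The goal of this section is the following pair of estimates.

\begin{thm}\label{t:int}
Assume \eqref{A1} and \eqref{A2}. Let $u$ be a minimizer of $E_\e$ in $B_{2r}$, with finite energy and $\e\le r/2$.
\begin{itemize}
\item[(a)] For every $p\ge1$,
\[E_\e(u;B_r)\le C_p\Big(r^{n-2}\log\frac r\e+\Big(\frac\e r\Big)^pE_\e(u;B_{2r})\Big).\]
\item[(b)] There are $\eta,\e_*>0$ such that, if $\e\le\e_*r$,
\[E_\e(u;B_{2r})\le\eta\,r^{n-2}\log\frac r\e\quad\Longrightarrow\quad E_\e(u;B_r)\lesssim r^{n-2}.\]
\end{itemize}
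The constants depend only on $n,\lambda,\Lambda,f$, and $C_p$ also on $p$.
\end{thm}

For the isotropic Landau-de Gennes energy, (b) is due to Canevari \cite{Can}, who proved it by a comparison argument on two-dimensional spheres. See \cite{CFW1} for isotropic energies in higher dimensions. The use of a compact, simply connected target to obtain universal bounds comes from Hardt, Kinderlehrer and Lin \cite{HKL}.

We measure comparison maps with the isotropic energy
\[I_\e(u;U)=\int_U|\nabla u|^2+\frac1{\e^2}f(u).\]
By \eqref{A1} we have $\lambda I_\e\le E_\e\le\Lambda I_\e$, so a minimizer satisfies
\begin{equation}\label{quasi}
I_\e(u;U)\le\frac\Lambda\lambda I_\e(w;U)\qquad\text{if }w-u\in H^1_0(U).
\end{equation}
This property is invariant under rigid motions of the domain. It is also invariant under dilations, if $\e$ is rescaled accordingly.

We write $Q_r(x)=x+(-r,r)^n$. We fix $z_0\in\N$, and $\delta_0>0$ such that, on the closed $\delta_0$-neighborhood of $\N$, the nearest point projection $\Pi$ is smooth and $f\lesssim\dist^2(\cdot,\N)$. The universal cover $\tN$ of $\N$ carries the lifted metric. It is compact because $\pi_1(\N)$ is finite.

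\subsection{Boundary modification}

Consider the grid of closed cubes with vertices in $b+h\Z^n$. Its \emph{cells} are the faces of these cubes, of all dimensions $0\le d\le n$. Cells of dimension one and two are called edges and squares. For a $d$-cell $F$ we compute $I_\e(u;F)$ with the tangential gradient and the measure $\Hm^d$, and we set
\[e(u;F)=h^{n-d}I_\e(u;F).\]
A map on a union of cells is \emph{cellular} if it has finite energy on each cell, and its restriction to each cell of positive dimension is in $H^1$, with traces equal to its values on the faces. A map of finite energy is cellular for a.e.\ $b$. By Fubini's theorem, for every $d$-cell $F$ of the grid $h\Z^n$ and every Borel subset $V$ of the domain,
\begin{equation}\label{fubini}
\fint_{[0,h]^n}h^{n-d}I_\e\big(u;(F+b)\cap V\big)\,db\le I_\e\big(u;(F+[0,h]^n)\cap V\big).
\end{equation}

A loop $g$ in $\R^k$ is \emph{trivial} if $\dist(g,\N)<\delta_0$ everywhere and $\Pi\circ g$ is contractible in $\N$. A \emph{link} from $z$ to $z'$ is a path made of three pieces, each run at constant speed in one third of the time. The first is the segment from $z$ to a nearest point of $\N$. The second is a path in $\N$ of length at most $\operatorname{diam}\tN$, ending at a point of $\N$ nearest to $z'$. The third is the segment from that point to $z'$.

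Let $R$ and $R'$ be cubes centered at the same vertex, with half-sides $mh$ and $(m-1)h$ for an integer $m\ge2$. We call $Y=\overline{R\setminus R'}$ a \emph{shell}. The cells of $Y$ that are not contained in $\partial Y=\partial R\cup\partial R'$ are called \emph{new}. No vertex is new, and each new edge joins $\partial R$ to $\partial R'$.

The next lemma is a variant of the constructions in \cite[Lemma~1]{Luc} and \cite[Lemma~2.3]{CL}. It is proved in Appendix~\ref{a:modif}.

\begin{lem}\label{l:modif}
Let $0<\e\le h/2$. Let $v$ be cellular on $\partial Y$, and extend it by a link on each new edge. Then there is $w\in H^1(Y;\R^k)$ with $w=v$ on $\partial Y$ such that, for every $n$-cell $C$ of $Y$,
\[
I_\e(w;C)\lesssim\sum_{F\subset C\cap\partial Y}e(v;F)+h^{n-2}\log\frac h\e .
\]
The logarithm can be replaced by $1$ for each $C$ such that $v$ is trivial on the boundary of every new square of $C$.
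\end{lem}

To check triviality we use a non-sharp form of the lower bounds of Jerrard \cite{Jer} and Sandier \cite{San}. A short proof is given in Appendix~\ref{a:lower}.

\begin{lem}\label{l:lower}
There are $\eta_0,\e_0>0$ with the following property. If $\e\le\e_0h$, and $v$ is cellular on a square $F$ with
\[I_\e(v;F)+hI_\e(v;\partial F)\le\eta_0\log\frac h\e,\]
then $v$ is trivial on $\partial F$.
\end{lem}

\subsection{Energy improvement at large scales}

\begin{lem}\label{l:improve}
There is $C_1>0$ with the following property. Let $0<h\le1/8$ and $\e\le h/2$, and let $u$ be a minimizer in $Q_2$ with finite energy. Then
\begin{equation}\label{improve1}
I_\e(u;Q_1)\le C_1\big(hI_\e(u;Q_2)+h^{-1}\leps\big).
\end{equation}
Suppose in addition that, for $b$ in a subset of $[0,h]^n$ of at least half the measure, $u$ is trivial on the boundary of every square of the grid $b+h\Z^n$ contained in $Q_2$. Then
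\begin{equation}\label{improve2}
I_\e(u;Q_1)\le C_1\big(hI_\e(u;Q_2)+h^{-1}\big).
\end{equation}
\end{lem}

\begin{proof}
Write $I=I_\e(u;Q_2)$. By \eqref{fubini} and Markov's inequality, for three quarters of the translations $b$ the map $u$ is cellular and
\begin{equation}\label{goodgrid}
\sum_{F\subset Q_2}e(u;F)\lesssim I .
\end{equation}
Fix such a $b$. Under the additional assumption, choose it also in the given subset. At least $1/(2h)$ of the cubes $R=b+[-mh,mh]^n$ satisfy $Q_1\subset R\subset Q_2$, and their boundaries are disjoint. For one of them,
\[\sum_{F\subset\partial R}e(u;F)\lesssim hI.\]
Set $v=u$ on $\partial R$ and $v=z_0$ on $\partial R'$, and choose arbitrary links. The shell contains $O(h^{1-n})$ cells. Hence the map $w$ of Lemma~\ref{l:modif}, extended by $z_0$ in $R'$, satisfies $I_\e(w;R)\lesssim hI+h^{-1}\leps$. By \eqref{quasi} this proves \eqref{improve1}.

Under the additional assumption, the restriction of $\Pi\circ u$ to the edges of $\partial R$ extends continuously to the $2$-skeleton of $\partial R$. This skeleton is simply connected because $n\ge3$. Therefore $\Pi\circ u$ has a continuous lift $\tilde u$ to $\tN$ on the union of the edges. Fix a lift $\tilde z_0$ of $z_0$. On a new edge starting at $x\in\partial R$, take as the middle part of the link the projection of a shortest path from $\tilde u(x)$ to $\tilde z_0$. On the boundary of each new square, $\Pi\circ v$ now lifts to a closed loop, so $v$ is trivial there. Lemma~\ref{l:modif} gives $I_\e(w;R)\lesssim hI+h^{-1}$, and \eqref{improve2} follows.
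\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{t:int}]
We start with an absorption argument in the spirit of \cite[\S\,2.8]{Sim2}. Let $\nu$ be a finite, absolutely continuous measure on $Q_2$, and let $0<r_*\le1$. Suppose that
\begin{equation}\label{absorb1}
\nu(Q_r(x))\le2^{-p}4^{-n}\nu(Q_{2r}(x))+Ar^{n-2}
\end{equation}
whenever $Q_{2r}(x)\subset Q_2$ and $r\in[r_*,1]$ is a power of $2$. We claim that
\begin{equation}\label{absorb2}
\nu(Q_1)\le2\cdot4^nA+(4r_*)^p\nu(Q_2).
\end{equation}
Let $M_i$ be the supremum of $\nu(Q_r(x))$ over the cubes with $r=2^{-i}$ and $Q_{2r}(x)\subset Q_2$. Split such a cube into $4^n$ cubes $Q_{r/4}(x')$. Since $Q_r(x')\subset Q_2$, we have $\nu(Q_{r/2}(x'))\le M_{i+1}$. So \eqref{absorb1} gives $M_i\le2^{-p}M_{i+1}+4^nA$ as long as $2^{-i-2}\ge r_*$. Iterating, and using $M_i\le\nu(Q_2)$ at the last step, we obtain \eqref{absorb2}.

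By scaling we may take $r=1$ in the theorem. The ball $B_1$ is covered by a bounded number of cubes $Q_s(x)$ with $s=1/(4\sqrt n)$ and $Q_{4s}(x)\subset B_2$. Rescaling once more, it suffices to estimate $I_\e(u;Q_1)$ for a minimizer in $Q_4$. We take $\nu=I_\e(u;\cdot)$.

To prove (a), fix $h\le1/8$ with $C_1h\le2^{-p}4^{-n}$. If $\e>h/2$, the estimate is obvious for $C_p$ large. Otherwise, \eqref{improve1} applied to rescalings of $u$ gives \eqref{absorb1} with $r_*=2\e/h$ and $A=C_1h^{-1}\leps$. Then \eqref{absorb2} is the desired bound.

To prove (b), fix $h$ as above with $p=1$. If $b$ satisfies \eqref{goodgrid}, then every square $F\subset Q_2$ satisfies
\[I_\e(u;F)+hI_\e(u;\partial F)\lesssim h^{2-n}I_\e(u;Q_2).\]
By Lemma~\ref{l:lower}, \eqref{improve2} therefore holds as soon as $\e$ and $I_\e(u;Q_2)/\leps$ are small enough. After rescaling, we find $\eta_1>0$ such that, for small $\e$ and $r\in[\sqrt\e,1]$,
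\[
\Theta(x,r):=r^{2-n}\nu(Q_{2r}(x))\le\eta_1\leps
\]
implies \eqref{absorb1} with $p=1$ and $A=C_1/h$. In that case, for small $\e$,
\[
\Theta(x,r/2)\le\tfrac12\Theta(x,r)+2^{n-2}C_1/h\le\eta_1\leps .
\]
Now assume $\nu(Q_4)\le\eta_1\leps$. Then $\Theta(x,1)\le\eta_1\leps$ for all $x\in Q_2$. By induction, \eqref{absorb1} holds for these $x$ and all dyadic $r\in[\sqrt\e,1]$. From \eqref{absorb2} we conclude that $\nu(Q_1)\lesssim1+\sqrt\e\leps\lesssim1$.
\end{proof}

\section{The defect set}\label{s:set}

This section does not use frame indifference. Flat points and charges are defined in \S\,\ref{ss:charge}.

\begin{thm}\label{t:set}
Assume \eqref{A1}, \eqref{A2} and \eqref{poly}. Along a subsequence, $\mu_j$ converges weakly$^*$ to a Radon measure $\mu$ on $\Omega$, whose support $S$ has the following properties.
\begin{itemize}
\item[(a)] $r^{n-2}\lesssim\mu(B_r(x))\lesssim r^{n-2}$ if $x\in S$ and $B_{3r}(x)\subset\Omega$.
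\item[(b)] The energy of $u_j$ is bounded on compact subsets of $\Omega\setminus S$. The maps $u_j$ converge to an $\N$-valued map $u_\star$, weakly in $H^1_{loc}(\Omega\setminus S)$ and in $W^{1,q}_{loc}(\Omega)$ for $1<q<2$.
\item[(c)] $S$ is $(n-2)$-rectifiable, and $\mu=\theta\,\Hm^{n-2}\res S$ with $1\lesssim\theta\lesssim1$.
\item[(d)] The charge is nontrivial at every flat point of $S$.
\end{itemize}
\end{thm}

\subsection{Density bounds and compactness}

\begin{proof}[Proof of Theorem~\ref{t:set}, (a) and (b)]
By \eqref{poly} and Theorem~\ref{t:int}(a), the measures $\mu_j$ are locally bounded, so a subsequence converges to some $\mu$. Applying Theorem~\ref{t:int}(a) again, now with $p=1$, we get $\mu(B_r(x))\lesssim r^{n-2}$ whenever $B_{3r}(x)\subset\Omega$.

If $\mu(B_r(x))<\eta(r/3)^{n-2}$, Theorem~\ref{t:int}(b) shows that the energy of $u_j$ is bounded in $B_{r/3}(x)$. In particular $x\notin S$. This proves the lower bound in (a). It also proves that the energy is locally bounded outside $S$.

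It remains to bound $\nabla u_j$ in $L^q_{loc}(\Omega)$. After rescaling we may work in $Q_1$, with $B_{3\sqrt n}\Subset\Omega$. In this paragraph constants may depend on the sequence. Call a dyadic subcube $Q_r(x)$ \emph{good} if the hypothesis of Theorem~\ref{t:int}(b) holds on $B_{2\sqrt nr}(x)$. On a good cube, H\"older's inequality gives $\int|\nabla u_j|^q\lesssim r^{n-q}$. For $r\ge\sqrt{\e_j}$, every other cube of half-side $r$ carries energy at least $cr^{n-2}\lj$ in its enlarged ball. These balls have bounded overlap, so there are $O(r^{2-n})$ such cubes. Hence there are also $O(r^{2-n})$ maximal good cubes of half-side $r$. The part of $Q_1$ not covered by good cubes with $r\ge\sqrt{\e_j}$ has measure $O(\e_j)$. Therefore
\[
\int_{Q_1}|\nabla u_j|^q\lesssim\sum_{i\ge0}2^{-i(2-q)}+\e_j^{1-q/2}\lj^{q/2},
\]
which is bounded. Since $\dist(u_j,\N)\to0$ in $L^2_{loc}$, a diagonal argument yields (b).
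\end{proof}

\subsection{Rectifiability}

We deduce rectifiability from a lower bound on projections. This is a classical route for quasiminimal sets \cite{DS}, and it was recently used for brittle fractures in \cite{Lab}.

\begin{lem}\label{l:proj}
Let $x\in S$ and $B_{10nr}(x)\subset\Omega$. Given any orthonormal frame, let $P_i$ be the orthogonal projections onto its coordinate $(n-2)$-planes, and let $\overline Q_{2r}(x)$ be the closed cube aligned with it. Then
\[\sum_i\Hm^{n-2}\big(P_i(S\cap\overline Q_{2r}(x))\big)\gtrsim r^{n-2}.\]
\end{lem}

\begin{proof}
We may assume that $x=0$, that $r=1$ and that the frame is the standard one. Suppose that the sum is less than $h^{n-2}/4$, for some $h\le1/8$. Since $S\cap\overline Q_2$ is compact, it has an open neighborhood $U$ such that $\sum_i\Hm^{n-2}(P_iU)<h^{n-2}/4$.

Choose $b$ uniformly at random in $[0,h]^n$. The squares of the grid $b+h\Z^n$ parallel to $\ker P_i$ are mapped by $P_i$ to a translate of $h\Z^{n-2}$. They meet $U$ with probability at most $h^{2-n}\Hm^{n-2}(P_iU)$. So with probability at least $3/4$, no square meets $U$.

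The energy of $u_j$ is bounded in $\overline Q_2\setminus U$. By \eqref{fubini}, with probability at least $3/4$, the total energy of $u_j$ on the parts of the edges and squares lying in $Q_2\setminus U$ is bounded by a constant independent of $j$. For large $j$, Lemma~\ref{l:lower} then shows that the additional assumption of Lemma~\ref{l:improve} holds. Dividing \eqref{improve2} by $\lj$ and letting $j\to\infty$, we get
\[1\lesssim\mu(Q_1)\lesssim h\,\mu(\overline Q_2)\lesssim h .\]
This is impossible when $h$ is a sufficiently small constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:set}(c)]
By (a) and \cite[Theorem~6.9]{Mat}, $\mu=\theta\,\Hm^{n-2}\res S$ with $\theta$ bounded above and below. Let $S'$ be the purely unrectifiable part of $S$, and suppose that $\Hm^{n-2}(S')>0$. By the Besicovitch-Federer theorem \cite[Theorem~18.1]{Mat}, the projection of $S'$ onto almost every $(n-2)$-plane is negligible. So there is a frame for which all the sets $P_i(S')$ are negligible. At $\Hm^{n-2}$-a.e.\ $x\in S'$ we have $\Hm^{n-2}((S\setminus S')\cap B_r(x))=o(r^{n-2})$, by \cite[Theorem~6.2]{Mat}. This contradicts Lemma~\ref{l:proj} for small $r$.
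\end{proof}

\subsection{Charges and gluing}\label{ss:charge}

A sequence $(v_j)$ in $H^1(U;\R^k)$ is \emph{admissible} in the open set $U$, with relatively closed singular set $\Sigma$ and constant $M$, if:
\begin{itemize}
\item $\limsup_j\lj^{-1}I_{\e_j}(v_j;B_r(x)\cap U)\le Mr^{n-2}$ for all $x$ and $r$;
\item the energy of $v_j$ is bounded on compact subsets of $U\setminus\Sigma$, and $v_j\to v_\star$ in $L^2_{loc}(U\setminus\Sigma)$.
\end{itemize}
Then $v_\star\in H^1_{loc}(U\setminus\Sigma;\N)$. The sequence $(u_j)$ is admissible in every $U\Subset\Omega$, with singular set $S\cap U$. Admissibility is preserved by passing to subsequences and by bilipschitz changes of variables. Dilations do not change $M$.

On a ball, every $H^1$ map into $\N$ has an $H^1$ lift to $\tN$, which is unique up to a deck transformation \cite{BC}. Consequently, if $V\subset U\setminus\Sigma$ is open and connected, $v_\star$ lifts to an $H^1_{loc}$ map from the universal cover of $V$ to $\tN$. This lift is equivariant under a homomorphism $\pi_1(V)\to\pi_1(\N)$, called the \emph{monodromy}. Changing the lift conjugates the monodromy. In particular each loop in $U\setminus\Sigma$ determines a conjugacy class in $\pi_1(\N)$, that is, a free homotopy class of loops in $\N$.

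We say that $\Sigma$ is \emph{tangent} at $y$ to the $(n-2)$-plane $T$ if $\Sigma\cap B_r(y)$ lies within distance $o(r)$ of $y+T$ as $r\to0$. The small circles centered at $y$ in $y+T^\perp$ then avoid $\Sigma$, and they all determine the same class once $T^\perp$ is oriented. This class, up to inversion, is the \emph{charge} at $y$.

A point $x\in S$ is \emph{flat} if the measures $r^{2-n}\mu(x+r\,\cdot)$ converge, as $r\to0$, to $\theta(x)\Hm^{n-2}\res T_x$ for some plane $T_x$. By Theorem~\ref{t:set}(c), $\Hm^{n-2}$-a.e.\ point of $S$ is flat. By the lower bound in Theorem~\ref{t:set}(a), at every flat point $\theta(x)\gtrsim1$ and $S$ is tangent to $T_x$.

\begin{lem}\label{l:glue}
Let $(v_j)$ and $(v'_j)$ be admissible in $B_2$ with constant $M$. Let $1/h\ge10$ be an integer and $A=B_1\setminus\overline B_{1-5h}$. Let $Z\subset\overline A$ be a compact set such that:
\begin{itemize}
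\item $Z$ contains the intersections of both singular sets with $\overline A$;
\item $Z$ is covered by at most $Mh^{3-n}$ balls of radius $h$;
\item $A\setminus Z$ is connected, and the two monodromies on $A\setminus Z$ are conjugate.
\end{itemize}
Then, along a subsequence, there are maps $w_j\in H^1(B_1;\R^k)$, equal to $v_j$ near $\partial B_1$ and to $v'_j$ in $B_{1-5h}$, such that
\[\limsup_j\lj^{-1}I_{\e_j}(w_j;A)\le C_Mh,\]
where $C_M$ does not depend on $h$.
\end{lem}

\begin{proof}
The radial bilipschitz map that sends each $B_r$ onto $Q_r$ changes $I_\e$ by a bounded factor. We may thus replace balls by cubes. The energies of $v_j$ and $v_j'$ in $A$ are at most $C_Mh\lj$ for large $j$, as one sees by covering $Z$. So it suffices to interpolate between them in a shell inside $A$.

Let $Y$ be the shell between $R=\overline Q_{1-2h}$ and $R'=\overline Q_{1-3h}$. For each of its cells $F$ we have $F+[0,h]^n\subset A$. Call $F$ \emph{clear} if $F+[0,h]^n$ does not meet $Z$. The faces of a clear cell are clear, and at most $C_Mh^{3-n}$ cells are not clear.

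By \eqref{fubini}, the average over $b\in[0,h]^n$ of $e(v_j;F+b)+e(v'_j;F+b)$ is bounded in $j$ if $F$ is clear. For the other cells it is at most $C_Mh^{n-2}\lj$, for large $j$. By Fatou's lemma there is a set of $b$ of positive measure such that, along a subsequence depending on $b$, the sum of these quantities over the clear cells is bounded, and the sum over the other cells is at most $C_Mh\lj$.

Passing beforehand to a subsequence that converges fast in $L^2$, we may also assume that $v_j\to v_\star$ and $v_j'\to v_\star'$ in $L^2$ on the translated clear edges, for a.e.\ $b$. The energy bound makes this convergence uniform. Choose lifts $\tilde v_\star$ and $\tilde v_\star'$ on the universal cover of $A\setminus Z$ that are equivariant under the \emph{same} homomorphism. For a.e.\ $b$ they are continuous along the lifts of the translated clear edges, including at the vertices. We fix a $b$ with all these properties, and translate $Y$ by $b$.

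Prescribe $v_j$ on $\partial R$ and $v_j'$ on $\partial R'$. On the new edges that are not clear, choose arbitrary links. Let $[x,x']$ be a clear new edge, with $x\in\partial R$, and lift it to $[\tilde x,\tilde x']$. For large $j$, the points $\Pi(v_j(x))$ and $\Pi(v_j'(x'))$ have unique lifts close to $\tilde v_\star(\tilde x)$ and $\tilde v_\star'(\tilde x')$. Join these lifts by a shortest path, and use its projection as the middle part of the link. Another lift of the edge would move both endpoints by the same deck transformation, so the homotopy class of this path does not depend on the lift.

A clear new square lies in $A\setminus Z$, and therefore lifts to the universal cover. Along its boundary, the projection onto $\N$ of the prescribed map lifts to a closed loop in $\tN$. So this map is trivial. By Lemma~\ref{l:modif}, the clear $n$-cells can be filled with bounded energy, and the others with total energy at most $C_Mh\lj+O(1)$.
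\end{proof}

\begin{lem}\label{l:flatglue}
Let $(v_j)$ and $(v_j')$ be admissible near $y$. Suppose that both singular sets are tangent to $T$ at $y$, and that both sequences determine the same class along the small oriented circles in $y+T^\perp$. Let $\delta>0$. For every sufficiently small $r$, and within any given subsequence, there are a further subsequence and maps $w_j$, equal to $v_j$ near $\partial B_r(y)$, such that
\[
\limsup_j\frac{E_{\e_j}(w_j;B_r(y))}{\lj}\le\limsup_j\frac{E_{\e_j}(v_j';B_r(y))}{\lj}+\delta r^{n-2}.
\]
\end{lem}

\begin{proof}
Fix $h$, and rescale $B_r(y)$ to $B_1$. If $r$ is small enough, both singular sets meet $\overline A$ inside $Z=\{x\in\overline A:\dist(x,T)\le h\}$. This set is covered by $O(h^{3-n})$ balls of radius $h$. The complement $A\setminus Z$ is homotopy equivalent to a circle in $T^\perp$, so the two monodromies are conjugate there. We apply Lemma~\ref{l:glue}, with $h$ so small that $\Lambda C_Mh\le\delta$, and scale back.
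\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:set}(d)]
Suppose that the charge is trivial at a flat point $x$. Apply Lemma~\ref{l:flatglue} with $v_j=u_j$ and $v_j'\equiv z_0$, whose singular set is empty. Minimality gives $\mu(B_r(x))=o(r^{n-2})$, which contradicts (a).
\end{proof}

\section{Frame-indifferent energies}\label{s:frame}

We now show that, under \eqref{A3}, the limit is governed by an isotropic mass.

\begin{thm}\label{t:frame}
In the setting of Theorem~\ref{t:set}, assume also \eqref{A3}.
\begin{itemize}
\item[(a)] Flat points with the same charge have the same density. In particular $\theta$ takes finitely many values, outside a negligible set.
\item[(b)] Let $\Phi$ be a smooth diffeomorphism of $\Omega$, equal to the identity outside a compact subset of an open set $U\Subset\Omega$. Then
\[\int_{S\cap U}\theta\,d\Hm^{n-2}\le\int_{\Phi(S)\cap U}\theta\circ\Phi^{-1}\,d\Hm^{n-2}.\]
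In particular the varifold $(S,\theta)$ is stationary.
\item[(c)] If $n=3$, every point of $S$ is the center of a ball in which $S$ is a finite union of radii.
\item[(d)] If $n=3$ and $\pi_1(\N)=\Z/2\Z$, then $\theta$ is constant and $S$ is locally a single segment without endpoints. For every ball $B\Subset\Omega$ whose boundary is transverse to $S$, the chords forming $S\cap B$ have the least total length among all pairings of their endpoints.
\end{itemize}
\end{thm}

\subsection{Transplanting the minimizer}

We write $\omega$ for the volume of the unit ball of $\R^{n-2}$.

\begin{lem}\label{l:transplant}
Let $(v_j)$ be admissible near $y$, with singular set tangent to a plane $T$ at $y$. Let $x$ be a flat point of $S$ with the same charge. Let $\delta>0$. For every sufficiently small $r$, and within any given subsequence, there are a further subsequence and maps $w_j$, equal to $v_j$ near $\partial B_r(y)$, such that
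\[\limsup_j\lj^{-1}E_{\e_j}(w_j;B_r(y))\le(\theta(x)+\delta)\,\omega r^{n-2}.\]
\end{lem}

\begin{proof}
Orient $T_x^\perp$ and $T^\perp$ so that the two classes agree. Since $n\ge3$, some $R\in SO(n)$ maps the first oriented plane to the second. Define
\[v'_j(y+R\zeta)=\rho(R)\,u_j(x+\zeta).\]
This sequence is admissible near $y$, and its singular set is tangent to $T$. Since $SO(n)$ is connected, the restriction of $\rho(R)$ to $\N$ is homotopic to the identity, and so it preserves free homotopy classes. By \eqref{A3}, $E_{\e_j}(v_j';B_r(y))=E_{\e_j}(u_j;B_r(x))$. Finally, $\mu(\overline B_r(x))=(\theta(x)+o(1))\,\omega r^{n-2}$ as $r\to0$. The conclusion follows from Lemma~\ref{l:flatglue}.
\end{proof}

This local replacement is made global by a covering argument, as in the relaxation method of \cite{BFM}.

\begin{prop}\label{p:replace}
Let $U$ be bounded and open, and let $(v_j)$ be admissible in a neighborhood of $\overline U$. Assume that its singular set $\Sigma$ is $(n-2)$-rectifiable, of locally finite measure, and that $\Hm^{n-2}(\Sigma\cap\partial U)=0$. Let $\vartheta$ be a bounded Borel function on $\Sigma$. Suppose that for $\Hm^{n-2}$-a.e.\ $y\in\Sigma\cap U$, the set $\Sigma$ is tangent to a plane at $y$, and $S$ has a flat point with the same charge and with density $\vartheta(y)$.

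Then for every $\delta>0$, along a subsequence, there are maps $w_j$ equal to $v_j$ outside a compact subset of $U$ such that
\[\limsup_j\lj^{-1}E_{\e_j}(w_j;U)\le\int_{\Sigma\cap U}\vartheta\,d\Hm^{n-2}+\delta .\]
\end{prop}

\begin{proof}
Let $m=\vartheta\,\Hm^{n-2}\res(\Sigma\cap U)$, and recall that $\vartheta\gtrsim1$ a.e.\ on $\Sigma\cap U$. Along a subsequence, the energy measures of $v_j$ divided by $\lj$ converge to a measure $\nu$. By admissibility, $\nu$ is supported in $\Sigma$ and has bounded upper $(n-2)$-density. Hence $\nu\le Cm$ on $\overline U$, for a constant $C$ depending on the sequence.

By rectifiability, $m(B_r(y))/(\omega r^{n-2})\to\vartheta(y)$ as $r\to0$, for $m$-a.e.\ $y$. Fix $\delta'>0$. The Vitali-Besicovitch theorem provides finitely many balls $B^i=B_{r_i}(y_i)\Subset U$, with disjoint closures and $m(\partial B^i)=0$, such that:
\begin{itemize}
\item Lemma~\ref{l:transplant} applies in $B^i$, with density $\vartheta(y_i)$ and error $\delta'$;
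\item $\vartheta(y_i)\,\omega r_i^{n-2}\le(1+\delta')\,m(B^i)$;
\item $m(U\setminus\bigcup_iB^i)\le\delta'$.
\end{itemize}
We modify $v_j$ in each of these balls in turn. The resulting maps satisfy
\[
\limsup_j\frac{E_{\e_j}(w_j;U)}{\lj}\le\sum_i(\vartheta(y_i)+\delta')\,\omega r_i^{n-2}+\nu\Big(\overline U\setminus\bigcup_iB^i\Big)\le m(U)+C'\delta',
\]
with $C'$ independent of $\delta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:frame}, (a) and (b)]
Let $x$ and $y$ be flat points with the same charge. Lemma~\ref{l:transplant} with $v_j=u_j$, together with minimality, gives $\mu(B_r(y))\le(\theta(x)+\delta)\,\omega r^{n-2}$ for small $r$. Hence $\theta(y)\le\theta(x)$, and equality follows by symmetry. There are finitely many charges, so (a) holds.

For (b), we may enlarge $U$ so that $\mu(\partial U)=0$, since this adds the same amount to both sides. The maps $v_j=u_j\circ\Phi^{-1}$ form an admissible sequence with singular set $\Phi(S)$, and they agree with $u_j$ outside a compact subset of $U$. If $x$ is flat, then $\Phi(S)$ is tangent to $D\Phi(x)T_x$ at $\Phi(x)$. The preimage under $\Phi$ of a small normal circle at $\Phi(x)$ is homotopic, outside a thin cone around $x+T_x$, to a normal circle at $x$. So the charges at $x$ and at $\Phi(x)$ are equal.

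We apply Proposition~\ref{p:replace} with $\vartheta=\theta\circ\Phi^{-1}$. Since $E_{\e_j}(u_j;U)\le E_{\e_j}(w_j;U)$, this gives the inequality in (b). Stationarity follows by taking $\Phi=\mathrm{id}+tX$, for a compactly supported smooth field $X$, and differentiating at $t=0$.
\end{proof}

\subsection{Dimension three}

Part (c) follows from the theory of Allard and Almgren \cite{AA}. We include the short argument that applies here.

\begin{proof}[Proof of Theorem~\ref{t:frame}(c)]
Assume $0\in S$, and let $\tau$ be a unit tangent to $S$. By stationarity, $\mu(B_s)/s$ is nondecreasing, and if it is constant on $(0,s_0)$ then $\mu$ is a cone in $B_{s_0}$ \cite[\S\S\,17, 19]{Sim1}. Let $D$ be its limit as $s\to0$. Testing the first variation with radial fields and using the coarea formula, we have for a.e.\ $s$
\[
D\le\frac{\mu(B_s)}s=\sum_{x\in S\cap\partial B_s}\theta(x)\abs{\tau\cdot\frac x{|x|}}\le N(s):=\sum_{x\in S\cap\partial B_s}\theta(x).
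\]
The coarea formula also gives $\int_0^rN(s)\,ds\le\mu(B_r)=(D+o(1))r$. By (a), for a.e.\ $s$ the number $N(s)$ belongs to a closed discrete set, namely the set of finite sums of the possible densities. Hence $N(s)=D$ on a set of radii of positive measure. For a.e.\ such radius $\mu(B_s)/s=D$, so $S\cap B_s$ is a cone. Having finite length, it consists of finitely many radii.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:frame}(d)]
There is only one nontrivial charge. By (a) and Theorem~\ref{t:set}(d), we have $\mu=\kappa\,\Hm^1\res S$ for a constant $\kappa$, and every segment of $S$ carries that charge.

Let $B\Subset\Omega$ be a ball whose boundary meets $S$ transversally at points $a_1,\dots,a_J$, none of which is a junction. We normalize so that $B=B_1$. The monodromy of $u_\star$ is nontrivial on a small loop in $\partial B$ around each $a_i$. The sum of these loops is null-homologous in $\partial B\setminus S$, so $J$ is even. We claim that for every pairing of the points $a_i$ by chords $\sigma_1,\dots,\sigma_{J/2}$,
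\begin{equation}\label{pairing}
\Hm^1(S\cap B)\le\sum_i\Hm^1(\sigma_i).
\end{equation}

Let $\Sigma$ be the union of the lines containing the chords. Let $\varphi_i$, with values in $\R/2\pi\Z$, be the angle around the $i$-th line. Fix a smooth noncontractible loop $\gamma\colon\R/2\pi\Z\to\N$, and set
\[
v_j'=z_0+\min\Big(1,\frac{\dist(\cdot,\Sigma)}{\e_j}\Big)\Big(\gamma\Big(\sum_i\varphi_i\Big)-z_0\Big).
\]
Then $|\nabla v_j'|\le C/\max(\dist(\cdot,\Sigma),\e_j)$. By \eqref{A2}, $f(v_j')$ is bounded, and it vanishes outside the $\e_j$-neighborhood of $\Sigma$. So $(v_j')$ is admissible in bounded sets, with singular set $\Sigma$. Its charge is nontrivial at each point lying on exactly one line.

Let $A$ be as in Lemma~\ref{l:glue}. By transversality there is $C$ such that, for small $h$, both $S\cap\overline A$ and $\Sigma\cap\overline A$ are contained in
\[Z=\bigcup_i\Big\{x\in\overline A:\abs{\frac x{|x|}-a_i}\le Ch\Big\}.\]
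The set $A\setminus Z$ is homotopy equivalent to a sphere with $J$ holes. Both monodromies are nontrivial around each hole, so they coincide. We use Lemma~\ref{l:glue} to join $u_j$ near $\partial B$ to $v_j'$ in $B_{1-5h}$. (Its proof only uses that the sequences are admissible in a neighborhood of $\overline B_1$.) We then apply Proposition~\ref{p:replace} in $B_{1-5h}$, with $\vartheta=\kappa$. Minimality gives
\[\kappa\,\Hm^1(S\cap B)\le\kappa\sum_i\Hm^1(\sigma_i)+C'h+\delta,\]
with $C'$ independent of $h$ and $\delta$. This proves \eqref{pairing}.

Now take for $B$ a small ball centered at a point of $S$, in which $S$ consists of $J\ge1$ radii. Then \eqref{pairing} forces every chord of every pairing to be a diameter. This is only possible if $J=2$ and the two radii are opposite. Hence $S$ is locally a single segment without endpoints. For a general ball with transverse boundary, $S\cap B$ is therefore a union of chords, and \eqref{pairing} is the asserted minimality.
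\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:LdG}]
Condition \eqref{coercive} gives \eqref{A1}. The potential $f_{LdG}$ has a nondegenerate minimum along $\N$ (see \cite{Can}) and is comparable to $|Q|^4$ at infinity, which gives \eqref{A2}. Since \eqref{A3} holds and $\pi_1(\N)=\Z/2\Z$, Theorems~\ref{t:set} and~\ref{t:frame} yield a), b) and the non-orientability in c).

On each ball compactly contained in $\Omega\setminus S$, the energy of $Q_j$ is bounded. By \cite[Proposition~B.1 and Theorem~1.2]{CL}, Landau-de Gennes minimizers with bounded energy converge, along a subsequence, strongly in $H^1_{loc}$ to a locally minimizing $W_{LdG}$-harmonic map, and locally uniformly outside its singular set. The limit must be $Q_\star$, and this completes the proof of c).
\end{proof}

\appendix

\section{Proof of the boundary modification lemma}\label{a:modif}

We need two facts about loops. First, let $g$ be an $H^1$ loop defined on the unit circle or on the boundary of the unit square, and let $\e\le1$. With $d=\dist(g,\N)$ we have
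\begin{equation}\label{oned}
\sup d^2\le\fint d^2+2\int d\,|d'|\lesssim\e\,I_\e(g).
\end{equation}
Second, every contractible loop $\gamma\in H^1(\mathbb S^1;\N)$ has an $\N$-valued extension to the unit disc, with Dirichlet integral at most $C\int|\gamma'|^2$. Indeed $\gamma$ lifts to the compact, simply connected manifold $\tN$. For such a target, embedded in a Euclidean space, the projection argument of Hardt and Lin \cite[Theorem~6.2]{HL} gives a $\tN$-valued extension whose Dirichlet integral is at most a constant times that of the harmonic extension.

\begin{proof}[Proof of Lemma~\ref{l:modif}]
By scaling we may assume that $h=1$ and $\e\le1/2$. We construct $w$ on the new cells, by induction on their dimension.

\emph{Edges.} By \eqref{A2}, on the segment from $z$ to a nearest point of $\N$ we have $f\lesssim f(z)$. Also, the squared length of this segment is at most $Cf(z)$. So a link from $z$ to $z'$ has energy at most $C(1+\e^{-2}f(z)+\e^{-2}f(z'))$.

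\emph{Squares.} Identify a new square with the unit disc by a bilipschitz map. Let $g$ be the boundary loop and $I$ its energy. We claim that $g$ has an extension with energy at most $C(I+\leps)$, and at most $CI$ if $g$ is trivial.

Suppose first that $\dist(g,\N)\ge\delta_0$ somewhere. Then $I\gtrsim1/\e$ by \eqref{oned}. Interpolate linearly between $g$ and $z_0$ in the annulus $1-\e<|x|<1$, and extend by $z_0$. Since $|g-z_0|^2\lesssim1+f(g)$, \eqref{A2} bounds the energy by $C(\e I+1/\e)\lesssim I$.

Suppose now that $\dist(g,\N)<\delta_0$ everywhere, and let $\gamma=\Pi\circ g$. Linear interpolation between $g$ and $\gamma$ in the annulus $1/2<|x|<1$ costs at most $CI$. If $\gamma$ is contractible, we fill the remaining disc as explained above, again at a cost of at most $CI$.

If $\gamma$ is not contractible, lift it to a path in $\tN$, and join the endpoints of this path by a shortest geodesic. The projection of the geodesic is a loop $\sigma$, with Lipschitz constant at most $C$, which is homotopic to $\gamma$ with fixed base point. Cut the annulus $1/4<|x|<1/2$ along a radius. On the boundary of the resulting rectangle, prescribe $\gamma$, $\sigma$, and the base point on both radial sides. This loop is contractible, so it can be filled in $\N$ at a cost of at most $C(I+1)$. Finally, use $\sigma(x/|x|)$ for $\e/4<|x|<1/4$, and interpolate linearly to $z_0$ in the disc of radius $\e/4$. This last step costs at most $C\leps$, and the claim follows.

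\emph{Cells of dimension $d\ge3$.} On such a cell $F$, extend the boundary values $0$-homogeneously from the center. As $d\ge3$, the extension belongs to $H^1(F)$, and $I_\e(w;F)\lesssim I_\e(w;\partial F)$.

The traces agree on common faces, so $w\in H^1(Y;\R^k)$. An $n$-cell has a bounded number of faces. Adding up the estimates on these faces proves the lemma.
\end{proof}

\section{The logarithmic lower bound}\label{a:lower}

\begin{proof}[Proof of Lemma~\ref{l:lower}]
Rescale to $h=1$, identify $F$ with the unit disc $D_1$, and extend $v$ to $D_3$ by $v(x/|x|)$. Then
\[I_\e(v;D_3)+I_\e(v;\partial D_1)\lesssim\eta_0\leps.\]
We may assume $\eta_0\le1$. For small $\e$, \eqref{oned} gives $\dist(v,\N)<\delta_0/2$ on $D_3\setminus D_1$. Suppose that $\Pi\circ v$ is not contractible on $\partial D_1$.

For $s\in[\e^{1/2},\e^{1/4}]$, consider the continuous map $v_s(x)=\fint_{D_s(x)}v$ on $\overline D_2$. The boundary loop is $\frac12$-H\"older continuous, so on $\partial D_2$ we have $|v_s-v|\lesssim(s\leps)^{1/2}$. For small $\e$ this is less than $\delta_0/2$, and $\Pi\circ v_s$ is not contractible on $\partial D_2$. Hence $\dist(v_s(x_s),\N)\ge\delta_0$ at some point $x_s\in\overline D_2$. On the other hand, by Poincar\'e's inequality and \eqref{A2},
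\begin{align*}
\dist(v_s(x_s),\N)&\le\fint_{D_s(x_s)}|v-v_s(x_s)|+\fint_{D_s(x_s)}\dist(v,\N)\\
&\lesssim s\fint_{D_s(x_s)}|\nabla v|+\frac\e s\leps^{1/2}.
\end{align*}
The last term tends to zero with $\e$, uniformly in $s$. Therefore $\fint_{D_s(x_s)}|\nabla v|\ge c/s$, for a constant $c>0$.

Let $\mathcal M$ be the uncentered maximal function of $|\nabla v|\mathbf 1_{D_3}$. We have shown that $\mathcal M\ge c/s$ on a disc of radius $s$. In other words, $|\{\mathcal M\ge t\}|\ge\pi c^2t^{-2}$ for all $t\in[c\e^{-1/4},c\e^{-1/2}]$. By the Hardy-Littlewood maximal theorem,
\[
\eta_0\leps\gtrsim\int_{D_3}|\nabla v|^2\gtrsim\int_{\R^2}\mathcal M^2=\int_0^\infty2t\,|\{\mathcal M\ge t\}|\,dt\ge\frac{\pi c^2}2\leps .
\]
This is a contradiction if $\eta_0$ is small enough.
\end{proof}

\end{document}
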